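# Accessibility implies exponential mixing in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every accessible, volume-preserving, partially hyperbolic $C^\infty$ diffeomorphism of a closed 3-manifold is exponentially mixing of all orders. Nothing is assumed about the dynamics in the center direction. In particular, exponential mixing holds on an open and dense set of smooth conservative partially hyperbolic diffeomorphisms in dimension three.

## 1. Introduction

Let $M$ be a closed connected 3-manifold with a smooth probability volume $m$. A diffeomorphism $f$ is *partially hyperbolic* if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into lines such that, for some $n\ge1$ and all $z$,
$$\|Df^n|E^s_z\|<\min(1,\|Df^n|E^c_z\|),\qquad \max(1,\|Df^n|E^c_z\|)<\|Df^n|E^u_z\|.$$
It is *accessible* if any two points are joined by a path made of finitely many arcs of stable and unstable leaves.

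How fast does such a system mix when the center is neither contracted nor expanded? Takahasi and Tsujii [TT] showed that a piecewise affine model, the heterochaos baker map with mostly neutral center, mixes at the sharp rate $n^{-3/2}$. That map is discontinuous and its bundle $E^s\oplus E^u$ is integrable.

For smooth conservative systems with one-dimensional center, accessibility implies mixing [BW, HHU], but the proofs give no rate. Finding rates is a well-known problem [Wi]. DeWitt and Dolgopyat conjectured that exponential mixing holds on an open and dense set of volume-preserving partially hyperbolic systems [DD, Conjecture 1.8]. The main known cases of exponential mixing are the following.

* The center has some hyperbolicity, for instance it is mostly contracting [D2].
* The center is isometric. This includes contact Anosov flows [D1, L] and smooth mixing Anosov flows in dimension three [T, TZ1].
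* The map is $C^r$-close, for a large $r$, to the time-one map of a generic volume-preserving Anosov flow in dimension three. This is a recent theorem of Tsujii and Zhang [TZ2].

We show that in dimension three accessibility alone suffices.

**Theorem 1.** *Let $f$ be an accessible partially hyperbolic $C^\infty$ diffeomorphism of $M$ preserving $m$. For every $d\ge2$ and $\beta\in(0,1]$ there are $C,c>0$ such that*
$$\Big|\int\prod_{i=1}^d\varphi_i\circ f^{n_i}\,dm-\prod_{i=1}^d\int\varphi_i\,dm\Big|\le Ce^{-c\min_{i\ne j}|n_i-n_j|}\prod_{i=1}^d\|\varphi_i\|_{C^\beta}$$
*for all $\varphi_i\in C^\beta(M)$ and $n_i\in\mathbb Z$.*

**Corollary 2.** *Let $\mathcal P$ be the set of partially hyperbolic $C^\infty$ diffeomorphisms of $M$ preserving $m$.*

1. *Exponential mixing holds on a $C^1$-open and $C^\infty$-dense subset of $\mathcal P$.*
2. *If $\pi_1(M)$ is not virtually solvable, every $f\in\mathcal P$ is exponentially mixing. So is every $f\in\mathcal P$ homotopic to an Anosov automorphism of $\mathbb T^3$.*
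3. *Every accessible $f\in\mathcal P$ is Bernoulli and satisfies the central limit theorem, with possibly zero variance, for Hölder observables.*

*Proof.* (1) Accessibility is $C^1$-open [Di] and $C^\infty$-dense [HHU] in $\mathcal P$. (2) In the first case $f$ is accessible [FP1, FP2]. In the second it is accessible or Anosov [HS]. (3) Exponentially mixing smooth volume-preserving diffeomorphisms are Bernoulli [DKR], and exponential mixing of all orders implies the central limit theorem [BG]. ∎

Part (1) is the DeWitt–Dolgopyat conjecture for smooth maps in dimension three. We do not treat higher dimensions, nor the measures other than volume covered by [TZ1, TZ2].

**Outline.** We show that functions constant along long unstable leaves are almost orthogonal, at high frequency, to functions constant along long stable leaves (Proposition 3.1). This makes correlations submultiplicative, so that mixing improves itself to exponential mixing. No anisotropic Banach space, Markov partition or center foliation is used.

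The use of non-integrability to produce high-frequency cancellation goes back to [D1, L]. The template function and its smooth/rough dichotomy come from [T, TZ1, EPZ]. The cells in Section 5 are relatives of the juliennes of Pugh and Shub used in [BW].

## 2. Conventions and standard facts

The conclusion of Theorem 1 passes to $f$ from an iterate, from the inverse, or from a lift to a finite cover. Accessibility passes to connected finite covers. Indeed, each accessibility class upstairs is $\sigma$-compact and projects onto $M$. It therefore has interior, and is open by continuity of the foliations.

We may thus assume that the bundles are spanned by unit vector fields with $Df^nX^\bullet=\mu_n^\bullet\,X^\bullet\circ f^n$, where $\mu_n^\bullet>0$, and that for some $\gamma>0$
$$\mu_1^s,\quad 1/\mu_1^u,\quad \mu_1^s/\mu_1^c,\quad \mu_1^c/\mu_1^u\ \le\ e^{-\gamma}.$$
Replacing $f$ by $f^{-1}$ if necessary, we are in one of two cases.

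* **(R)** $E^s\oplus E^u$ is not uniformly $C^2$ along stable leaves.
* **(S)** $E^s\oplus E^u$ is uniformly $C^2$ along both stable and unstable leaves.

Here "uniformly" means with bounded derivatives. A family of functions is *uniformly smooth* if each derivative is bounded over the family. An object on $M$ is *$s$-smooth* if it is uniformly smooth along stable leaves.

We use the following standard facts, and their unstable analogues; see [BP, HPS, PS, PSW].

* **(F1)** The fields $X^\bullet$ are Hölder. The field $X^s$ is uniquely integrable, its flow $\phi^s_t$ is Hölder for bounded $t$, and its leaves are uniformly smooth.
* **(F2)** $E^s\oplus E^c$ is $s$-smooth, by the $C^r$ section theorem along the leaves expanded by $f^{-1}$.
* **(F3)** If $\varphi$ is Hölder and $z,z'$ lie on a stable arc of bounded length, then $\sum_{n\ge0}(\varphi(f^nz)-\varphi(f^nz'))$ converges exponentially to a Hölder function of $(z,z')$. If $\varphi$ is $s$-smooth, the partial sums are uniformly smooth in $z'$. In particular, $f^n$ on such an arc, written in arclength and divided by $\mu_n^s(z)$, is uniformly smooth together with its inverse.
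* **(F4)** Stable holonomies between smooth transversals have positive Hölder Jacobians. The field $X^s$ has a Hölder divergence with respect to $m$, namely $\sum_{n\ge0}\mu^s_n\,(X^s\log\mu^s_1)\circ f^n$. Hence $\phi^s_t$ has a positive Hölder Jacobian, and one can integrate by parts along leaves.

We also use two further facts.

* **(F5)** By interpolation, a uniformly smooth function of size $O(\delta)$ on a fixed interval has derivative $O(\delta^{1-\sigma})$ for every $\sigma>0$. Similarly, a Hölder function on $M$ that is uniformly $C^2$ along stable leaves has a Hölder derivative along them.
* **(F6)** $f$ is mixing [BW, HHU].

**Boxes.** Fix finitely many small charts with coordinates $z=(y,q)\in\mathbb R\times\mathbb R^2$, in which $m$ is Lebesgue measure and $E^s$ is transverse to the planes $y=\mathrm{const}$. A *plaque* is a stable arc that is the graph of a map $W\colon Y\to\mathbb R^2$, where $Y$ is a fixed compact interval centered at $0$. A *box* is the union of the plaques with $W(0)$ in a fixed disc.

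Put $z_W=(0,W(0))$, and let $dW$ be Lebesgue measure in $W(0)$. By (F4), $dm=J\,dy\,dW$, where $J>0$ is Hölder and is the Jacobian of $W(0)\mapsto W(y)$. Fix a smooth partition of unity $\{\chi\}$ with each $\chi$ supported in the interior of a box. Everything extends to slightly larger boxes, which we use without comment.

**Constants.** We fix $\theta\in(0,1)$ that is a Hölder exponent for the finitely many Hölder objects attached to $f$ and the boxes. Constants $C_0,c_0>0$ depend only on $f$ and the boxes. Constants $C,c>0$ and implied constants may also depend on fixed parameters, such as $\varepsilon,K,O,\eta,T$ below, but never on time, scale or frequency. All may change from line to line.

## 3. Reduction to a high-frequency estimate

Let $\|\cdot\|$ be the norm of $L^2(m)$, and let $H^\sigma$ denote the usual Sobolev spaces. Put
$$Ug=g\circ f^{-1},\qquad \|g\|_u=\|g\|+\|X^ug\|,\qquad \|h\|_s=\|h\|+\|X^sh\|.$$
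For $\bullet=s,u$ let $A^\bullet g=\int_0^1g\circ\phi^\bullet_\tau\,d\tau$. By (F4),
$$\|X^uU^ng\|\le e^{-\gamma n}\|X^ug\|,\qquad \|A^ug\|_u\le C\|g\|,\qquad \|A^ug-g\|\le C\|X^ug\|.\tag{3.1}$$
The same holds with $s$ and $U^{-n}$ in place of $u$ and $U^n$. The operators
$$A^u_N=U^NA^uU^{-N},\qquad A^s_N=U^{-N}A^sU^N$$
average along long leaves.

Fix $\psi^0\in C_c^\infty(\mathbb R^3)$ with integral $1$, and write $\psi^0_\lambda=\lambda^3\psi^0(\lambda\,\cdot)$. For large $k$ put $I_kg=\sum_\chi\chi\cdot(\psi^0_{2^k}*g)$, the convolutions being taken in the charts. Then $I_k\to\mathrm{Id}$ strongly, and
$$S_kg:=(I_{k+1}-I_k)g=\sum_\chi\chi\cdot(\psi_{2^k}*g),\qquad\text{where }\psi=\psi^0_2-\psi^0,\quad\int\psi=0 .$$

**Proposition 3.1.** *For every sufficiently small $\varepsilon>0$ there are $C,c,k_0>0$ and integers $0\le N_k\le\varepsilon k$ such that $\mathcal T_k=(A^s_{N_k})^*S_kA^u_{N_k}$ satisfies $\|\mathcal T_k\|_{L^2\to L^2}\le Ce^{-ck}$ for $k\ge k_0$.*

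This is proved in Sections 4–7. We first deduce the theorem.

**Lemma 3.2.** *For every $b\ge0$ there are $\sigma\in(0,1)$ and a bounded operator $\mathcal T\colon H^{-\sigma}\to H^\sigma$ such that, for $n'\ge n\ge0$ and $g,h\in C^1$,*
$$\big|\langle U^{n+n'}g,h\rangle-\langle\mathcal TU^ng,U^{-n'}h\rangle\big|\le Ce^{-cn}\big(\|g\|_u+e^{-bn}\|g\|_{H^1}\big)\|h\|_s.$$

*Proof.* We have $\|S_kU^ng\|\le C2^{-k}e^{C_0n}\|g\|_{H^1}$. Choose $L$ with $2^{-L}e^{C_0+b}\le e^{-1}$, and apply Proposition 3.1 with $\varepsilon\le1/(2L)$.

By (F1) and (F4), $(A^\bullet_N)^*$ maps $C^1$ to $C^\theta\subset H^{\theta/2}$ with norm at most $Ce^{C_0N}$. So $\mathcal T_k$ and $\mathcal T_k^*$ map $L^2$ to $H^{\theta/2}$ with norm at most $Ce^{C_0k}$. Interpolate this with Proposition 3.1. For small $\sigma$, the norms of $\mathcal T_k\colon L^2\to H^{2\sigma}$ and $\mathcal T_k\colon H^{-2\sigma}\to L^2$ are at most $Ce^{-ck}$. Interpolating again gives the same bound from $H^{-\sigma}$ to $H^\sigma$. Put
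$$\mathcal T=I_{k_0}+\sum_{k\ge k_0}\mathcal T_k .$$

Compare this with $\mathrm{Id}=I_{k_0}+\sum_{k\ge k_0}S_k$ in the pairing $\langle U^ng,U^{-n'}h\rangle$. In both series, the terms with $k>Ln$ contribute at most the stated error. For $k\le Ln$ we have $N_k\le n/2$, so (3.1) gives
$$\|(A^u_{N_k}-\mathrm{Id})U^ng\|\le Ce^{-\gamma n/2}\|g\|_u,\qquad \|(A^s_{N_k}-\mathrm{Id})U^{-n'}h\|\le Ce^{-\gamma n/2}\|h\|_s.$$
Summing over these $k$ finishes the proof. ∎

*Proof of Theorem 1.* Let $\Pi g=g-\int g\,dm$, and let $\mathsf r(n)$ be the norm of $U^n\Pi\colon H^\sigma\to H^{-\sigma}$, with $\sigma$ from Lemma 3.2 for $b=0$. The operator $U^{n+n'}-U^{n'}\mathcal TU^n$ is uniformly bounded on $L^2$ and is $O(e^{-cn})$ from $H^1$ to $H^{-1}$. By interpolation,
$$\mathsf r(n+n')\le C\,\mathsf r(n)\mathsf r(n')+Ce^{-cn}\qquad(n'\ge n).$$
By mixing and the compactness of $H^\sigma\subset L^2$, we have $\mathsf r(n)\to0$. The numbers $x_j=2C\sup_{n\ge2^jn_0}\mathsf r(n)$ satisfy
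$$x_{j+1}\le\tfrac12x_j^2+2C^2e^{-c2^jn_0}.$$
For large $n_0$, induction gives $x_j\le2^{-2^j}$. So $\mathsf r(n)$ decays exponentially.

Lemma 3.2 with $b=0$ now gives $\|U^{-n}\Pi h\|_{H^{-1}}\le Ce^{-cn}\|h\|_s$. By interpolation, such a bound holds in every Sobolev space of negative order. Insert it into Lemma 3.2 with an arbitrary $b$:
$$|\langle U^{n+n'}g,\Pi h\rangle|\le Ce^{-cn}\big(\|g\|_u+e^{-bn}\|g\|_{H^1}\big)\|h\|_s.\tag{3.2}$$

Let $\|\varphi_i\|_{C^1}\le1$ and $n_1\le\dots\le n_d$. Write the largest gap as $n_{l+1}-n_l=n+n'$ with $n'\in\{n,n+1\}$, and put
$$g=\prod_{i\le l}\varphi_i\circ f^{n_i-n_l},\qquad h=\prod_{i>l}\varphi_i\circ f^{n_i-n_{l+1}}.$$
Then $\|g\|_u,\|h\|_s\le C$ and $\|g\|_{H^1}\le Ce^{C_0dn}$. By (3.2) with $b=C_0d$, the multiple correlation equals $\int g\int h+O(e^{-cn})$. Induction on $d$ proves the theorem for $C^1$ functions, and mollification extends it to $C^\beta$. ∎

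## 4. Porosity and recurrence

The first lemma is a form of the mean porosity theorem [KR].

**Lemma 4.1.** *Let $E\subset[0,1]^d$ be measurable. Suppose that for every $x\in E$ there are at least $n$ integers $j\ge0$ such that $B(x,2^{-j})$ contains a ball of radius $\sigma2^{-j}$ disjoint from $E$. Then $|E|\le Ce^{-cn}$, with $C,c$ depending only on $d$ and $\sigma$.*

*Proof.* Assume $|E|>0$. The sets $H_j=\{p:\sigma2^{-j-1}\le\mathrm{dist}(p,E)\le2^{-j}\}$ have bounded overlap. Let $\mathcal M$ be the Hardy–Littlewood maximal operator. By Fubini and the weak $(1,1)$ inequality,
$$cn|E|\le\int_E\sum_j2^{jd}|H_j\cap B(x,2^{-j})|\,dx\le C\int_{[-1,2]^d}\mathcal M1_E\le C|E|\log\frac C{|E|}.\qquad∎$$

Accessibility enters through the next lemma. Orbits that avoid an open set too often split into two parts, one rare on every unstable leaf and one rare on every stable leaf. If $T$ divides $N$, the *$T$-blocks* are the $N/T$ consecutive intervals of length $T$ that partition $\{0,\dots,N-1\}$.

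**Lemma 4.2.** *Let $O\subset M$ be open and nonempty, and let $\eta>0$. There are $T,C,c$ such that for every positive multiple $N$ of $T$ there are nonnegative functions with $w+w^u+w^s=1$, of Lipschitz constant at most $Ce^{C_0N}$, with the following properties.*

*(a) If $w(z)>0$, then all but at most a fraction $\eta$ of the $T$-blocks contain a time $i$ with $f^{-i}z\in O$.*

*(b) For every $z$, $\displaystyle\int_{-1}^1\big(w^u(f^N\phi^u_\tau z)+w^s(f^{-N}\phi^s_\tau z)\big)\,d\tau\le Ce^{-cN}$.*

*Proof.* Let $\bullet_l$ be alternately $s$ and $u$. Put $V_0=O$ and $V_{l+1}=\bigcup_{|\tau|<1}\phi_\tau^{\bullet_l}V_l$. By accessibility and compactness, $V_{l_*}=M$ for some $l_*$. Working downwards from $O_{l_*}=M$, compactness gives open sets $O_l\Subset V_l$ and $r>0$ such that:

* the $r$-neighborhood of $O_0$ lies in $O$;
* if $\mathrm{dist}(z,O_{l+1})<r$, then $B(\phi^{\bullet_l}_\tau z,2r)\subset O_l$ for some $|\tau|<1$.

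Let $\eta_l=4^{-l}\eta$, $T_l=L^{l_*-l}$ and $T=T_0$, where $L$ is a large integer. Let $G_l$ be the set of $z$ whose backward orbit visits $O_l$ in all but at most a fraction $\eta_l$ of the $T_l$-blocks. Since $G_{l_*}=M$, the sets $G_0$ and $B_l=G_{l+1}\setminus G_l$ cover $M$.

Let $d_N(z,z')=\max_{0\le i<N}\mathrm{dist}(f^{-i}z,f^{-i}z')$. Normalize the functions $(r-d_N(\cdot,G))_+$, for $G$ in this cover, to have sum $1$. Let $w$ be the one attached to $G_0$. Let $w^\bullet$ be the sum of those attached to the $B_l$ with $\bullet_l=\bullet$. The Lipschitz bound and (a) follow.

For (b), fix $l$ and put $n=N/T_l$. For a point of $B_l$, more than $\eta_ln$ of the $T_l$-blocks have no visit to $O_l$. At most $2\eta_{l+1}n=\eta_ln/2$ of the $T_l$-blocks have fewer than $L/2$ visits to $O_{l+1}$. So there is a set $\mathcal I$ of at least $\eta_ln/2$ blocks, each with no visit to $O_l$ and at least $L/2$ visits to $O_{l+1}$.

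Suppose $\bullet_l=u$, and put $p(\tau)=f^N\phi^u_\tau z$. Let $E_{\mathcal I}$ be the set of $\tau\in[-1,1]$ such that $p(\tau)$ is at $d_N$-distance less than $r$ from a point of $B_l$ admitting the given $\mathcal I$. For $\tau\in E_{\mathcal I}$ and every time $i$ in these blocks, $f^{-i}p(\tau)$ is within $r$ of $M\setminus O_l$. For at least $L\eta_ln/4$ of these times it is also within $r$ of $O_{l+1}$.

At such a time, the unstable arc of radius $2$ about $f^{-i}p(\tau)$ contains an arc of radius $r$ at distance at least $r$ from $M\setminus O_l$. By bounded distortion, its preimage under $f^{N-i}$ is a hole in $E_{\mathcal I}$ at scale $1/\mu^u_{N-i}(\phi^u_\tau z)$ near $\tau$. Each dyadic scale arises from boundedly many $i$. Lemma 4.1 gives
$$|E_{\mathcal I}|\le Ce^{-cL\eta_ln},$$
with $C,c$ independent of $L$. There are at most $2^n$ choices of $\mathcal I$, so (b) follows for large $L$. The case $\bullet_l=s$ is the same, with $p(\tau)=f^{-N}\phi^s_\tau z$ and the iterate $f^{-N-i}$. ∎

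## 5. Nearby stable plaques

Fix a box. For $z=(y,W(y))$ and $\bullet=c,u$, put
$$\kappa^\bullet(z)=\lim_{n\to\infty}\frac{\mu_n^\bullet(z_W)}{\mu_n^\bullet(z)},\qquad Z^\bullet=\kappa^\bullet X^\bullet,\qquad Z^s(z)=(1,\dot W(y)).$$
These are Hölder. Define $e^\bullet_W(y)\in\mathbb R^2$ by $(0,e^\bullet_W(y))\equiv Z^\bullet(z)$ modulo $E^s_z$. Let $\alpha^c_W(y),\alpha^u_W(y)$ be the dual basis.

For a local stable leaf $L$ passing near a point $z\in M$, define $\nu(z,L)=(\nu^c,\nu^u)$ by $\exp_z(\nu^cX^c+\nu^uX^u)\in L$. Taylor's formula gives
$$\nu(fz,fL)=(\mu_1^c(z)\nu^c,\ \mu_1^u(z)\nu^u)+O(|\nu|^2),\tag{5.1}$$
and likewise for $f^{-1}$. In a ball of radius $\rho$ the three line fields are constant up to $O(\rho^\theta)$. So if $z,z'$ lie on one local stable leaf, $p\in L$, and the three points are within $O(\rho)$ of each other, then
$$\nu(z,L)\text{ and }\nu(z',L)\text{ equal the }(X^c,X^u)\text{-components of }\exp_z^{-1}p,\text{ up to }O(\rho^{1+\theta}).\tag{5.2}$$
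For the same reason, with $z=(y,W(y))$,
$$\alpha^\bullet_W(W'-W)(y)=\nu^\bullet(z,W')/\kappa^\bullet(z)+O(|\nu|^{1+\theta}).\tag{5.3}$$
Throughout this section $\delta>0$ is small.

**Lemma 5.1.** *If $|W'-W|\le\delta$ at $y_1$ and at $y_2$, then the values of $\alpha^u_W(W'-W)$ at $y_1$ and $y_2$ differ by $O(\delta^{1+c_0})$.*

*Proof.* Let $z_i=(y_i,W(y_i))$. Let $n$ be the first time with $\mu^s_n(z_W)\le\rho:=\delta\mu^u_n(z_W)$. Then $n\asymp\log(1/\delta)$ and $\rho\asymp\mu^s_n(z_W)\le\delta^{c_0}$.

Follow the vector $\nu(f^jz_i,f^jW')/(\delta\mu_j^u(z_i))$ from $j=0$ to $j=n$. By (5.1), while it is bounded, each step preserves its $u$-component and contracts its $c$-component, up to an error $O(\rho)$. So it stays bounded, and
$$\nu^u(f^nz_i,f^nW')=\mu^u_n(z_i)\big(\nu^u(z_i,W')+O(\delta^{1+c_0})\big).$$
By (5.2), the left sides for $i=1,2$ differ by $O(\rho^{1+\theta})$. Divide by $\mu^u_n(z_W)$ and use (F3) and (5.3). ∎

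The next lemma is our substitute for translation along a center foliation. Let $n(W)$ be the first time with
$$\mu^s_n(z_W)\le\rho(W):=\delta\mu^c_n(z_W).$$
Then $n(W)\asymp\log(1/\delta)$, and $f^{n(W)}W$ has length comparable to $\rho(W)$. For $j\le n(W)$,
$$\delta\mu_j^c(z_W)\le C\min(e^{-\gamma j},\delta e^{C_0j})\le C\delta^{c_0}.\tag{5.4}$$

**Lemma 5.2.** *There is $c_1>0$ with the following property. Let $n=n(W)$, let $p$ be within $c_1\rho(W)$ of $f^nz_W$, and let $L$ be its local stable leaf. Then $f^{-n}p$ lies on a plaque $W'$, and uniformly on $Y$*
$$W'=W+t\,e^c_W+O(\delta^{1+c_0}),\qquad t=\frac{\nu^c(f^nz_W,L)}{\mu^c_n(z_W)}\in[-\delta,\delta].$$

*Proof.* Let $z\in W$ and $\rho=\rho(W)$. By (5.2), $\nu(f^nz,L)=\nu(f^nz_W,L)+O(\rho^{1+\theta})$.

Follow the vector $\nu(f^jz,f^{j-n}L)/(\delta\mu^c_j(z))$ from $j=n$ down to $j=0$. By (5.1) and (5.4), while it is bounded, each step preserves its $c$-component and contracts its $u$-component by a factor at most $e^{-\gamma}$, up to an error $O(\delta^{c_0})$. So it stays bounded, and
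$$\nu(z,f^{-n}L)=(t\kappa^c(z),0)+O(\delta^{1+c_0}).$$
As $z$ runs over a slight extension of $W$, the corresponding points of $f^{-n}L$ trace a stable arc containing a plaque $W'$. The arc $f^nW$ extends a distance comparable to $\rho$ on both sides of $f^nz_W$. Hence $p\in f^nW'$ and $|t|\le\delta$ if $c_1$ is small. Now apply (5.3). ∎

**Lemma 5.3.** *There are a finite Borel partition $\{\mathcal C_i\}$ of the plaques of the box, plaques $W_i$, weights $m_i>0$ and a Borel function $t(W)\in[-\delta,\delta]$ such that the following hold for all intervals $I$ with $|I|\ge\delta^{1+c_0}$.*

*(i) $W=W_i+t(W)e^c_{W_i}+O(\delta^{1+c_0})$ for $W\in\mathcal C_i$.*

*(ii) The set $\{W\in\mathcal C_i:t(W)\in I\}$ has measure at most $Cm_i|I|/\delta$.*

*(iii) For each fixed $C_1$, every plaque $W$ and every $y\in Y$,*
$$\sum\big\{m_i:\ |W_i(y)-W(y)|\le C_1\delta,\ \ \alpha^u_W(W_i-W)(y)\in I\big\}\le C\delta|I|\log^2(1/\delta).$$

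*Proof.* Sort the plaques into $O(\log^2(1/\delta))$ classes according to $n=n(W)$ and the dyadic number $\rho$ with $\rho\le\rho(W)<2\rho$. In each class choose a maximal family $\{W_i\}$ such that the points $f^nz_{W_i}$ are $c_1\rho$-separated. Assign each $W$ of the class to an index $i$ with $f^nz_W$ within $c_1\rho$ of $f^nz_{W_i}$. Put $m_i=\rho^3$. Lemma 5.2 gives $t(W)$ and (i).

For $W\in\mathcal C_i$, the arc $f^nW$ lies within $C\rho$ of $f^nz_{W_i}$. By (5.2), in the exponential chart there its $X^c$-coordinate is $\mu^c_n(z_{W_i})t(W)+O(\rho^{1+\theta})$. So the union of the arcs with $t(W)\in I$ has volume at most $C\rho^3(|I|/\delta+\rho^\theta)$. Since $f$ preserves volume, (ii) follows.

Within a class, the balls $B(f^nz_{W_i},c_1\rho/2)$ are disjoint and have volume comparable to $m_i$. Suppose $i$ is counted in (iii). By Lemma 5.2, the preimage of its ball under $f^n$ lies on plaques $W'$ satisfying
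$$|W'(y)-W(y)|\le C\delta,\qquad \mathrm{dist}\big(\alpha^u_W(W'-W)(y),I\big)\le C\delta^{1+c_0}.$$
Here we used $\alpha^u_W(e^c_{W_i})(y)=O(\delta^\theta)$. By (F4), the union of all such plaques has volume at most $C\delta|I|$. Summing over the classes gives (iii). ∎

## 6. The template

Give $TM/E^s$ the quotient metric. Let $(\bar e^c,\bar e^\perp)$ be the orthonormal frame with $\bar e^c$ in the direction of $X^c$ and $\bar e^\perp$ on the side of $X^u$. It is $s$-smooth by (F2). Write
$$Df\,\bar e^c=\bar\mu^c\bar e^c,\qquad Df\,\bar e^\perp=\bar\mu^u(\bar e^\perp+\zeta\bar e^c),\qquad \Lambda=\bar\mu^c/\bar\mu^u.$$
These coefficients are $s$-smooth. The *template* is the Hölder function $a$ such that $\bar e^\perp+a\bar e^c$ spans the image of $E^u$. It satisfies $a\circ f=\Lambda a+\zeta$. With $\Lambda_n=\prod_{i=1}^n\Lambda\circ f^{-i}$, this gives
$$a=\sum_{j=0}^{n-1}\Lambda_j\,\zeta\circ f^{-j-1}+\Lambda_n\,a\circ f^{-n}.\tag{6.1}$$

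The cocycles $\mu_1^\bullet$ and $\bar\mu^\bullet$ describe the same action in two continuous trivializations of a line bundle. It follows that along a plaque, modulo $E^s$,
$$Z^c=k^c\bar e^c,\qquad Z^u=k^u(\bar e^\perp+a\bar e^c),\qquad k^\bullet(z)=k^\bullet(z_W)\prod_{j\ge0}\frac{\bar\mu^\bullet(f^jz_W)}{\bar\mu^\bullet(f^jz)}.$$
By (F3), the functions $k^\bullet\asymp1$ are uniformly smooth along plaques. Thus $e^c_W$ and $\alpha^u_W$ are uniformly smooth in $y$, and
$$\alpha^c_W=\tilde\alpha_W-a_W\,\alpha^u_W,\qquad a_W(y)=\big((k^u/k^c)\,a\big)(y,W(y)),\tag{6.2}$$
with $\tilde\alpha_W$ uniformly smooth.

### The rough case

Let $z=(y,W(y))$ and let $r>0$ be small. The arcs $f^n(\phi^s_{[-1,1]}f^{-n}z)$ are strictly nested, with lengths comparable to $r_n=\mu^s_n(f^{-n}z)$. Let $n(y,r)$ be the least $n$ for which this arc lies in the part of $W$ over $[y-r,y+r]$. Then $r_{n(y,r)}\asymp r$.

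Let $\mathrm{Pol}_K$ denote the real polynomials of degree at most $K$.

**Lemma 6.1.** *Assume (R). There is $K_0$ such that for every $K\ge K_0$ there is a nonempty open set $O$ with the following properties, where $n=n(y,r)$.*

*(a) The function $x\mapsto a_W(y+rx)$ is within $C\Lambda_n(z)$ of $\mathrm{Pol}_K$ in $C^\theta[-1,1]$.*

*(b) If $f^{-n}z\in O$, its distance from $\mathrm{Pol}_K$ in $C^0[-1,1]$ is at least $c\Lambda_n(z)$.*

*Proof.* By (F3), the $j$-th term of (6.1) contributes $\Lambda_j(z)u_j(xr/r_j)$ to $a_W(y+rx)$, with $u_j$ uniformly smooth. Subtract its Taylor polynomial of degree $K$. If $K_0\ge2$ is large, the remainder has $C^{K+1}$ norm at most
$$C\Lambda_j(z)(r_n/r_j)^{K+1}\le C2^{j-n}\Lambda_n(z).$$
Thus $a_W(y+rx)$ equals, modulo $\mathrm{Pol}_K$, the function $\Lambda_n(z)F(x)$, where
$$F(x)=u(x)+\tilde u(x)\,a(\phi^s_{\vartheta(x)}f^{-n}z).$$
Here $u,\tilde u,1/\tilde u$, the diffeomorphism $\vartheta$ and its inverse are bounded in $C^3$, and $\vartheta([-1,1])\supset[-1,1]$. This proves (a).

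Suppose $F$ is within $\sigma\le1$ of $\mathrm{Pol}_K$ in $C^0$. The approximating polynomial is bounded in $C^0$, hence in $C^3$. So $\tau\mapsto a(\phi^s_\tau f^{-n}z)$ is within $C\sigma$, in $C^0[-1,1]$, of a fixed ball of $C^3[-1,1]$ whose radius depends on $K$.

The $C^0$-closure of this ball is bounded in $C^2$. By (R), there is $z_0$ such that $\tau\mapsto a(\phi^s_\tau z_0)$ lies outside this closure. Its distance from the ball stays bounded below as $z_0$ moves in a small open set $O$. For $f^{-n}z\in O$ this bounds $\sigma$ from below, proving (b). ∎

**Lemma 6.2.** *Assume (R), and let $K$ and $O$ be as above. There is $\eta>0$ such that the following holds for large $N$, with $w$ from Lemma 4.2 and $\ell=e^{-\gamma N/4}$. Let $W$ be a plaque and $Y'\subset Y$ an interval of length between $\ell/2$ and $\ell$. Let $B\colon Y'\to\mathbb C$ be measurable, with $|B|\le1$ and $B(y)=0$ whenever $w(y,W(y))=0$. Put*
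$$\mathcal G(s)=\sup_{P\in\mathrm{Pol}_K}\Big|\frac1\ell\int_{Y'}B\,e^{i(P-sa_W)}\,dy\Big|.$$
*Then $\displaystyle\frac1S\int_{-S}^S\mathcal G(s)\,ds\le Ce^{-cN}$ for all $S\ge e^{C_0N}$.*

*Proof.* For $\mathbf p=(y,h)\in\mathbb R\times\mathbb R^{K+1}$ and $\upsilon\in\{0,1\}^{K+1}$, put
$$y_\upsilon=y+\upsilon\cdot h,\qquad \Phi(\mathbf p)=\sum_\upsilon(-1)^{|\upsilon|}a_W(y_\upsilon).$$
Extend $B$ by zero. Weyl differencing, that is, repeated use of Cauchy–Schwarz, removes $P$ and gives
$$\mathcal G(s)^{2^{K+1}}\le C\ell^{-K-2}\int e^{-is\Phi(\mathbf p)}\prod_\upsilon B^{(\upsilon)}(y_\upsilon)\,d\mathbf p,$$
where $B^{(\upsilon)}$ is $B$ or $\bar B$ according to the parity of $|\upsilon|$. Average over $s$. It then suffices to prove $|E|\le C\ell^{K+2}e^{-cN}$, where
$$E=\{\mathbf p:\ B(y_\upsilon)\ne0\text{ for all }\upsilon,\ \ |\Phi(\mathbf p)|\le S^{-1/2}\}.$$
This set lies in a cube of side $2\ell$. We show that it is porous at many scales.

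*Good scales.* Call a dyadic $r\in[\ell^2,\ell]$ *good* for $y$ if $f^{-n'}(y,W(y))\in O$ for some $n'$ with $0\le n'-n(y,r)\le2T$. In this range $n(y,r)\le N/2+C$, and each value of $n$ comes from at most $C_0$ scales. By Lemma 4.2(a), if $B(y)\ne0$ then at most $C_0\eta N$ scales fail to be good.

There are at least $\gamma N/4$ scales. Take $\eta=\gamma/(2^{K+4}C_0)$. Then for each $\mathbf p\in E$, at least $\gamma N/8$ scales are good for all the $y_\upsilon$ at once.

Fix $\mathbf p\in E$ and such a scale $r$. Let $\Lambda_*$ be the largest of the numbers $\Lambda_{n(y_\upsilon,r)}(y_\upsilon,W(y_\upsilon))$, attained at $\upsilon^*$. Note that $\Lambda_*\ge e^{-C_0N}$.

*A point where $\Phi$ is large.* Apply Lemma 6.1(b) at a radius $r'\le r$ with $n(y_{\upsilon^*},r')=n'$. It shows that $a_W$ has distance at least $c\Lambda_*$ from $\mathrm{Pol}_K$ on $[y_{\upsilon^*}-r,y_{\upsilon^*}+r]$. Whitney's inequality [Wh] bounds the distance of a continuous function from $\mathrm{Pol}_K$ on an interval by a constant times its largest $(K+1)$-st difference there. So some such difference in this interval satisfies $|\Delta_x^{K+1}a_W(y')|\ge c\Lambda_*$.

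Let $\mathbf e_i$ be the standard basis of $\mathbb R^{K+1}$. Put $\mathbf d_i=(0,\mathbf e_i)$ if $\upsilon^*_i=1$, and $\mathbf d_i=(1,-\mathbf e_i)$ otherwise. Moving along $\mathbf d_i$ moves $y_\upsilon$ at unit speed if $\upsilon_i=\upsilon^*_i$, and fixes it otherwise. Hence, identically,
$$\Delta_{x\mathbf d_1}\cdots\Delta_{x\mathbf d_{K+1}}\Phi=\pm\Delta_x^{K+1}a_W(y_{\upsilon^*}).$$
Evaluate this at $\mathbf p+(y'-y_{\upsilon^*},0)$. It follows that $\sup|\Phi|\ge c\Lambda_*$ on the ball of radius $Cr$ about $\mathbf p$.

*A hole.* Rescale this ball to unit size. By Lemma 6.1(a) at radius $Cr$, $\Phi$ is a polynomial of degree at most $K$ plus a function of $C^\theta$ norm at most $C\Lambda_*$. All norms on such polynomials are equivalent, so
$$\|\Phi\|_{C^\theta}\le C(\sup|\Phi|+\Lambda_*)\le C\sup|\Phi|.$$
The original ball therefore contains a ball of radius $cr$ on which $|\Phi|\ge c\Lambda_*>S^{-1/2}$. This is a hole in $E$. Lemma 4.1 completes the proof. ∎

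### The smooth case

Assume (S). Let $\hat\alpha$ be the unit 1-form with kernel $E^s\oplus E^u$ and $\hat\alpha(X^c)>0$. In a chart, put
$$\omega=(\partial_{X^s}\hat\alpha)(X^u)-(\partial_{X^u}\hat\alpha)(X^s).$$
This is Hölder by (F5). As for the exterior derivative, second derivatives of a coordinate change cancel, so $\omega$ does not depend on the chart. Multiplying $\hat\alpha$ by a function that is $C^1$ along both foliations multiplies $\omega$ by that function. Since $f^*\hat\alpha$ is such a multiple, we have $|\omega\circ f|\asymp|\omega|$.

**Lemma 6.3.** *Assume (S).*

*(a) There is a Hölder function $\tilde\omega$ on the box, with $|\tilde\omega|\asymp|\omega|$, such that at every $y$ with $|W'(y)-W(y)|\le\delta$,*
$$\frac d{dy}\,\alpha^c_W(W'-W)=\tilde\omega(y,W(y))\,\alpha^u_W(W'-W)+O(\delta^{1+c_0}).$$

*(b) $\omega$ is not identically zero.*

*Proof.* (a) Put $z=(y,W(y))$ and $z'=(y,W'(y))$. Suppose first that $W'$ meets the local unstable leaf of $z$ within distance $O(\delta)$ of $z$. Then $z'$ is reached from $z$ by an unstable and a stable arc of length $O(\delta)$. With $\tau=\alpha^u_W(W'-W)(y)$ and some $\sigma=O(\delta)$, we have up to $O(\delta^{1+\theta})$
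$$z'-z=\tau Z^u+\sigma Z^s,\qquad \hat\alpha_{z'}-\hat\alpha_z=\tau\,\partial_{Z^u}\hat\alpha+\sigma\,\partial_{Z^s}\hat\alpha.$$
Hence $\hat\alpha_z(z'-z)=O(\delta^{1+\theta})$. Using $\hat\alpha(Z^s)=0$ at both points,
$$\begin{aligned}\frac d{dy}\hat\alpha_z(z'-z)&=(\partial_{Z^s}\hat\alpha)(z'-z)-(\hat\alpha_{z'}-\hat\alpha_z)(Z^s(z'))\\&=\tau\big[(\partial_{Z^s}\hat\alpha)(Z^u)-(\partial_{Z^u}\hat\alpha)(Z^s)\big]+O(\delta^{1+\theta}).\end{aligned}$$
Now $\alpha_W^c(W'-W)=\hat\alpha_z(z'-z)/\hat\alpha_z(0,e^c_W)$. The denominator equals $\hat\alpha(Z^c)\asymp1$ and is uniformly $C^1$ in $y$. This proves (a) in this case, with $\tilde\omega$ equal to the bracket divided by $\hat\alpha(Z^c)$.

In general, apply Lemma 5.2 to $W'$, with a large multiple of $\delta$ in place of $\delta$, and move $p$ in the $X^c$ direction. This gives a continuous family of plaques
$$W''=W'+te^c_{W'}+O(\delta^{1+c_0}),\qquad |t|\le C\delta.$$
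Their values at $y$ form a curve within $o(\delta)$ of a segment through $W'(y)$ in the direction $e^c_W(y)$. The plaques through the local unstable leaf of $z$ similarly give a curve within $o(\delta)$ of a segment through $W(y)$ in the direction $e^u_W(y)$. For large $C$ these two plane curves must cross. So some $W''$ falls under the first case.

By (F5), $W''-W'-te^c_{W'}$ is $O(\delta^{1+c_0})$ in $C^1$. By (F1) and (F5), $e^c_{W'}-e^c_W$ is $O(\delta^{c_0})$ in $C^1$. Finally, $\alpha^c_W$ is bounded in $C^1$, $\alpha^c_W(e^c_W)=1$ and $\alpha^u_W(e^c_W)=0$. So replacing $W''$ by $W'$ changes both sides of (a) by $O(\delta^{1+c_0})$.

(b) Suppose $\omega\equiv0$, and let $|W'(0)-W(0)|=\delta$. By (a) and Lemma 5.1, both coordinates $\alpha^\bullet_W(W'-W)$ are constant up to $O(\delta^{1+c_0})$ for as long as $|W'-W|\le C\delta$. By continuity this persists on all of $Y$.

Hence $(y,W(0))\mapsto(y,W(y))$ is a $C^1$ diffeomorphism whose derivative sends $e^\bullet_W(0)$ to $e^\bullet_W(y)$. In the coordinates $(y,W(0))$, the bundle $E^s\oplus E^u$ is spanned by $\partial_y$ and the continuous line field $e^u_W(0)$ on the transversal.

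An integral curve of this line field lifts to a $C^1$ surface tangent to $E^s\oplus E^u$. By Peano's theorem and the unique integrability of $X^u$, this surface contains an unstable arc through each of its points. So the curve is locally the projection of that arc, and the line field is uniquely integrable. Thus $E^s\oplus E^u$ is tangent to a two-dimensional foliation whose leaves contain the accessibility classes. This contradicts accessibility. ∎

## 7. Proof of Proposition 3.1

We need one elementary estimate.

**Lemma 7.1.** *Let $\Xi\ge1$. On $[0,1]$, let $\varphi$ be real, and assume $\|\varphi'\|_{C^\theta}\le C\Xi$, $|B|\le C$ and $\|B\|_{C^\theta}\le C\Xi^{\theta/2}$. Then*
$$\Big|\int_0^1Be^{i\varphi}\Big|\le C'\,\Xi^{-\theta/10}+C'\,\big|\{B\ne0,\ |\varphi'|<\Xi^{1-\theta/10}\}\big|.$$

*Proof.* Cut $[0,1]$ into intervals of length $r\asymp\Xi^{-1+\theta/5}$. If an interval contains a point with $|\varphi'|\ge\Xi^{1-\theta/10}$, freeze $B$ and linearize $\varphi$ there. The mean over that interval is
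$$O(\Xi^{\theta/2}r^\theta+\Xi r^{1+\theta}+\Xi^{-1+\theta/10}/r)=O(\Xi^{-\theta/10}).$$
Bound the other intervals trivially. ∎

**Parameters.** Choose them in the following order.

1. $C_*$ is large, depending only on $f$ and the boxes.
2. $\varepsilon>0$ is any sufficiently small number.
3. $K\ge16/(\gamma\varepsilon)$ is an integer, with $K\ge K_0$ in case (R).
4. In case (R), $O$ and $\eta$ come from Lemmas 6.1 and 6.2. In case (S), $O=\{|\omega|>\frac12\max|\omega|\}$ and $\eta=\frac12$.
5. $T$ comes from Lemma 4.2.
6. $k$ is large, and $N=N_k\in[\varepsilon k/2,\varepsilon k]$ is a multiple of $T$.

Put
$$\lambda=2^k,\qquad R=e^{C_*N},\qquad D=R^{5/\theta},\qquad \delta=D/\lambda,\qquad \ell=e^{-\gamma N/4}.$$
Then $\ell^{K+1}\le\lambda^{-2}$, and the functions of Lemma 4.2 have Lipschitz constant $O(R)$.

Call a quantity *negligible* if it is $O(D^{C_0}\lambda^{-c_0})$. The exponents here do not depend on $\varepsilon$ or on later choices, and only finitely many such bounds occur. So for small $\varepsilon$ all negligible quantities are $o(1/R)$.

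We use Schur's test in two forms. A kernel on $\mathbb R^3$ has negligible operator norm if it is supported in $|z-z'|\le C\delta$ and bounded by $\lambda^3$ times a negligible quantity. By (F4), the same holds for a kernel on pairs of plaques that is supported in $|W'(y)-W(y)|\le C\delta$, for a fixed $y$, and bounded by $\lambda^2$ times a negligible quantity.

**Step 1: removing exceptional orbits.** Let $g=A^u_Ng_0$ and $h=A^s_Nh_0$, where $g_0,h_0$ are smooth, real and of $L^2$ norm $1$. We must show $|\langle S_kg,h\rangle|\le Ce^{-cN}$.

By (3.1), $\|g\|_u+\|h\|\le C$ and $\|X^sh\|\le Ce^{-\gamma N}$. By Cauchy–Schwarz, (F4) and Lemma 4.2(b),
$$\|w^ug\|^2\le C\int|U^{-N}g_0(z)|^2\int_0^1w^u(f^N\phi^u_{-\tau}z)\,d\tau\,dm(z)\le Ce^{-cN}.$$
Likewise $\|w^sh\|\le Ce^{-cN}$. The commutator of $w^u$ with convolution by $\psi_\lambda$ is negligible. So we may insert the factor $w$ into $\langle S_kg,h\rangle$.

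In each box, replace $h$ by its mean $\bar h(W)$ on each plaque. This costs $C\|X^sh\|$ by Poincaré's inequality, and $\|\bar h\|\le C$. It remains to bound
$$\int\chi w\,(\psi_\lambda*g)\,\bar h\,dm$$
in one box.

**Step 2: averaging in the unstable direction.** Put $z_\tau=z+\tau Z^u(z)/\lambda$ and
$$Qg(z)=\frac1R\int_0^R(\psi_\lambda*g)(z_\tau)\,d\tau.$$
We have
$$\frac d{d\tau}(\psi_\lambda*g)(z_\tau)=\frac{\kappa^u(z)}\lambda\int X^u(z)\cdot\nabla\psi_\lambda(z_\tau-z')\,g(z')\,dz'.$$
Replacing $X^u(z)$ by $X^u(z')$ costs a negligible operator. Integration by parts then turns the integral into $\psi_\lambda*(X^ug+g\,\mathrm{div}X^u)(z_\tau)$. Because of the factor $1/\lambda$, this term is negligible too. So $Qg-\psi_\lambda*g$ is negligible in $L^2$ of the box, and it suffices to prove
$$\mathcal B:=\|Q^*(\chi w\bar h)\|^2\le Ce^{-cN}.\tag{7.1}$$

**Step 3: a kernel on pairs of plaques.** Let $\Psi(v)=\int\psi(x)\psi(x+v)\,dx$, which has integral zero. The kernel of $QQ^*$ is
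$$\frac{\lambda^3}{R^2}\int_0^R\!\!\int_0^R\Psi\big(\lambda(z'-z)+\tau'Z^u(z')-\tau Z^u(z)\big)\,d\tau\,d\tau'.$$
It is supported in $|z'-z|\le CR/\lambda$. Write $z=(y,W(y))$, $z'=(y',W'(y'))$ and $v^\bullet=\lambda\,\alpha^\bullet_W(W'-W)(y)$. At negligible cost, replace $Z^u(z')$ and $(\chi wJ)(z')$ by their values at $z$, and replace $z'-z$ by
$$(y'-y)Z^s(z)+(0,W'(y)-W(y)).$$
Integrating the kernel over $y'$ then gives
$$\lambda^2\iint\Theta(\tau)\,\Psi\big(\sigma Z^s+(v^u-\tau)Z^u+v^cZ^c\big)\,d\sigma\,d\tau,\qquad \Theta(\tau)=\frac1R\Big(1-\frac{|\tau|}R\Big)_+,$$
with the fields evaluated at $z$.

Replace $\Theta(\tau)$ by $\Theta(v^u)$. The error is $O(\lambda^2R^{-2})$ and is supported where $|v^u|\le2R$ and $|v^c|\le C$. By Schur's test it contributes $O(1/R)$. Put
$$\Psi_z(t)=(\chi wJ)^2(z)\iint\Psi(\sigma Z^s+\tau Z^u+tZ^c)\,d\sigma\,d\tau .$$
We obtain
$$\mathcal B=\lambda^2\iint\bar h(W)\bar h(W')\int_Y\Theta(v^u)\,\Psi_{(y,W(y))}(v^c)\,dy\,dW\,dW'+O(1/R).\tag{7.2}$$

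The functions $\Psi_z$ are supported in a fixed interval, are bounded in $C^1$, and have integral zero. They depend on $z$ in a Hölder way, with constant $O(R)$. Therefore
$$|\hat\Psi_z(\xi)|\le C\min(|\xi|,|\xi|^{-1}),\qquad \|z\mapsto\hat\Psi_z(\xi)\|_{C^\theta}\le CR,\qquad \hat\Psi_z=0\ \text{ if }w(z)=0.\tag{7.3}$$

**Step 4: a center coordinate.** Apply Lemma 5.3. Let $\varsigma=\lambda\delta^{1+c_0}$, which is negligible, and put
$$p_i=\frac{\lambda^2m_i}D,\qquad F_i(t)=\frac D{m_i\varsigma}\int_{\mathcal C_i}1_{[0,\varsigma]}\big(t-\lambda t(W)\big)\,\bar h(W)\,dW.$$
Each $F_i$ is supported in $[-2D,2D]$. By Lemma 5.3(ii) and Cauchy–Schwarz,
$$\lambda^{-2}\sum_ip_i\|F_i\|_{L^2(\mathbb R)}^2\le C.\tag{7.4}$$

From now on the subscript $i$ stands for $W_i$, and $\Psi_{i,y}=\Psi_{(y,W_i(y))}$. Put $v_{ij}=\lambda(W_j-W_i)$ and $v^\bullet_{ij}=\alpha^\bullet_i(v_{ij})$. Lemma 5.3(iii) says that for all $i$, all $y$, and all intervals with $|I|\ge1/R$,
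$$\sum\{p_j:\ |v_{ij}(y)|\le CD,\ v^u_{ij}(y)\in I\}\le Ck^2|I|.\tag{7.5}$$

Let $W\in\mathcal C_i$ and $W'\in\mathcal C_j$ satisfy $|W'(y)-W(y)|\le C\delta$. By Lemma 5.3(i), up to negligible errors,
$$v^u=v^u_{ij}(y),\qquad v^c=v^c_{ij}(y)+\lambda t(W')-\lambda t(W),\qquad \Psi_{(y,W(y))}=\Psi_{i,y}.$$
For all other pairs, the integrand in (7.2) vanishes both before and after these substitutions. We may also shift $\lambda t(W)$ and $\lambda t(W')$ by any amounts in $[0,\varsigma]$. Averaging over these shifts gives
$$\mathcal B=\lambda^{-2}\sum_{i,j}p_ip_j\int_Y\Theta(v^u_{ij})\iint F_i(t)F_j(t')\,\Psi_{i,y}(v^c_{ij}+t'-t)\,dt\,dt'\,dy+O(1/R).\tag{7.6}$$

**Step 5: Fourier transform.** Cut $Y$ into intervals $Y'$ of length between $\ell/2$ and $\ell$, and fix one of them. The function $\tilde\alpha_i(v_{ij})$ has $C^{K+1}$ norm $O(\lambda)$. By (6.2), there is $P_{ij}\in\mathrm{Pol}_K$ with
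$$v^c_{ij}=P_{ij}-a_iv^u_{ij}+O(1/\lambda)\quad\text{on }Y'.$$

Call $y\in Y'$ *active* if $|v^u_{ij}(y)|\le R$ and $|v^c_{ij}(y)|\le5D$. Only active points contribute to (7.6), and at them $|P_{ij}|\le6D$. Let $E_{ij}$ be the union of those components of $\{y\in Y':|P_{ij}(y)|\le8D\}$ that contain an active point. Discard the pairs with no active point. For the others, let $\tau_{ij}\in[-R,R]$ be the value of $v^u_{ij}$ at one active point.

At any point of $E_{ij}$ with $|v^u_{ij}|\le2R$ we have $|v_{ij}|\le CD$. Lemma 5.1 then shows that $v^u_{ij}-\tau_{ij}$ is negligible at that point. By continuity this holds on all of $E_{ij}$. By (7.5), applied also with $i$ and $j$ exchanged,
$$\sup_i\sum_jp_j|E_{ij}|+\sup_j\sum_ip_i|E_{ij}|\le Ck^2R\,\ell.\tag{7.7}$$

On $E_{ij}$ replace $v^u_{ij}$ by $\tau_{ij}$ and $v^c_{ij}$ by $P_{ij}-\tau_{ij}a_i$. By (7.4) and (7.7), the total error over all $Y'$ is negligible. The contribution of $Y'$ becomes
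$$\frac{\lambda^{-2}}{2\pi}\int\sum_{i,j}p_ip_j\,\mathcal K_{ij}(\xi)\,\hat F_i(\xi)\overline{\hat F_j(\xi)}\,d\xi,$$
where, writing $\mathrm i=\sqrt{-1}$,
$$\mathcal K_{ij}(\xi)=\Theta(\tau_{ij})\int_{E_{ij}}\hat\Psi_{i,y}(\xi)\,e^{\mathrm i\xi(P_{ij}-\tau_{ij}a_i)}\,dy.$$
By (7.7), $\sum_ip_i|\mathcal K_{ij}|\le Ck^2\ell$. There are $O(1/\ell)$ intervals $Y'$. So by Schur's test, Plancherel's theorem and (7.4), the bound (7.1) follows from
$$\sum_jp_j|\mathcal K_{ij}(\xi)|\le C\ell\,e^{-cN}\qquad\text{for all }i\text{ and }\xi.\tag{7.8}$$

**Step 6: cancellation.** If $|\xi|\notin[R^{-1/2},R^{1/2}]$, then (7.8) follows from (7.3) and (7.7). Fix $i$ and $\xi$ with $|\xi|\in[R^{-1/2},R^{1/2}]$, and put $B(y)=\hat\Psi_{i,y}(\xi)$. This amplitude does not depend on $j$.

*Indices with $E_{ij}\ne Y'$.* Each component of $E_{ij}$ has an endpoint with $|P_{ij}|=8D$ and a point with $|P_{ij}|\le6D$. Rescale the component to $[0,1]$, and put $\varphi=\xi P_{ij}$ and $\Xi=|\xi|D$. Since $\varphi\in\mathrm{Pol}_K$, both $\sup|\varphi'|$ and $\|\varphi'\|_{C^1}$ are comparable to $\Xi$. The Remez inequality gives
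$$|\{|\varphi'|<\Xi^{1-\theta/10}\}|\le C\,\Xi^{-\theta/(10K)}.$$
The amplitude $Be^{-\mathrm i\xi\tau_{ij}a_i}$ has $C^\theta$ norm at most $CR^2\le C\,\Xi^{\theta/2}$, by the choice of $D$. Lemma 7.1 gives
$$|\mathcal K_{ij}|\le CR^{-1}|E_{ij}|\,e^{-cN}.$$
By (7.7), these indices satisfy (7.8).

*Indices with $E_{ij}=Y'$, in case (R).* Here $|\mathcal K_{ij}|\le CR^{-1}\ell\,\mathcal G(\xi\tau_{ij})$, where $\mathcal G$ is the function of Lemma 6.2 for $W_i$ and a fixed multiple of $B$. It is Lipschitz with a bounded constant. Group the $\tau_{ij}$ into intervals of length $1/R$, and use (7.5) at any one point of $Y'$. The sum of $p_j|\mathcal K_{ij}|$ over these indices is at most
$$Ck^2\ell\Big(R^{-1/2}+\frac1R\int_{-2R}^{2R}\mathcal G(\xi\tau)\,d\tau\Big).$$
Since $C_*$ is large, Lemma 6.2 applies with $S=2|\xi|R\ge R^{1/2}$. This gives (7.8).

*Indices with $E_{ij}=Y'$, in case (S).* By (7.5), those with $|\tau_{ij}|\le R^{3/4}$ contribute at most $Ck^2\ell R^{-1/4}$. For the others, Lemma 6.3(a) shows that on $Y'$ the phase equals, up to a constant and a negligible error,
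$$\varphi(y)=\xi\tau_{ij}\int^y\tilde\omega(x,W_i(x))\,dx.$$
Rescale $Y'$ to $[0,1]$ and put $\Xi=|\xi\tau_{ij}|\ell\ge R^{1/4}\ell$. Then $\|\varphi'\|_{C^\theta}\le C\Xi$. By the Lipschitz bound in Lemma 4.2, $\|B\|_{C^\theta}\le Ce^{C_0N}$.

Where $B\ne0$, the backward orbit visits $O$ within $N$ steps. Since $|\omega\circ f|\asymp|\omega|$, we have $|\varphi'|\ge ce^{-C_0N}\Xi$ there. For large $C_*$ these bounds give $\|B\|_{C^\theta}\le C\,\Xi^{\theta/2}$, and $|\varphi'|\ge\Xi^{1-\theta/10}$ wherever $B\ne0$. Lemma 7.1 yields $|\mathcal K_{ij}|\le CR^{-1}\ell e^{-cN}$, and (7.7) gives (7.8).

This proves (7.8), hence (7.1). Since $N\ge\varepsilon k/2$, Proposition 3.1 follows, and the proof of Theorem 1 is complete. ∎
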